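# On the $u$-invariants of function fields and the Schur indices of algebras over intersections of quadrics

Claude

*Autonomous unpublished manuscript*

2020 Mathematics Subject Classification: Primary 11E81, 16K50; Secondary 12F20, 14L24, 14M10.

**Abstract.** For each even integer $N\ge 8$, we construct a field $E$ all of whose finitely generated extensions of transcendence degree $b$ have $u$-invariant $2^bN$. Hence Kaplansky's conjecture, that a finite $u$-invariant is a power of $2$, fails for function fields; for example, $u(E(t))$ can equal $20$. The construction depends on an index reduction theorem for arbitrary systems of quadratic forms in characteristic zero. Given a division algebra $D$ of degree $2^d$, $d\ge 3$, any $r$ forms in more than $(2d+2)r$ variables acquire a common nontrivial zero over a regular extension which keeps $D$ a division algebra. This bound is optimal.

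**Key words:** $u$-invariant; Function field; System of quadratic forms; Schur index; Index reduction; Transfer; Semistability; Hilbert series.

## 1. Introduction and statements of the main results

The subject of this paper is the set of values taken by the $u$-invariant on function fields. We show that these values need not be powers of $2$, in any transcendence degree (Theorem 1.2). For this purpose we find the optimal number of variables which guarantees that a system of quadratic equations can be solved without lowering the index of a division algebra of degree $2^d\ge 8$ (Theorem 1.1).

All fields are of characteristic zero, apart from finite fields in (1.1) and Lemma 3.3. Undefined notions concerning quadratic forms and simple algebras can be found in [5; 12]. For a field $F$ and $r\ge 1$, we write $u_r(F)$ for the supremum of those $n$ for which some $r$ quadratic forms in $n$ variables over $F$ have no common nontrivial zero. Thus $u_1(F)=u(F)$. Using $r$ disjoint sets of variables, one sees that $u_r(F)\ge r\,u(F)$. The Schur index of a central simple algebra $A$ is denoted by $\mathrm{ind}(A)$. An $F$-variety $X$ is called *$d$-admissible* if it is geometrically integral and
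$$\mathrm{ind}(A\otimes_L L(X))=\mathrm{ind}(A)$$
for every field extension $L/F$ and every central simple $L$-algebra $A$ with $2^{d+1}\nmid \mathrm{ind}(A)$.

Kaplansky [10] conjectured that a finite $u$-invariant is a power of $2$. The known computations for function fields agree with this:

(1.1) (i) A finitely generated extension of transcendence degree $b$ of an algebraically closed, finite or $p$-adic field has $u$-invariant $2^b$, $2^{b+1}$ or $2^{b+2}$, respectively (see [22, Ch. 5] and [21; 7; 16]).

(ii) The results of Harbater, Hartmann and Krashen [7] and of Becher, Daans and Mehmeti [1] on curves over Henselian fields reduce the question to function fields over the residue field, at the cost of multiplying by a power of $2$.

For arbitrary fields the conjecture is false. Merkurjev [19] realized all positive even integers as $u$-invariants, and odd values were obtained by Izhboldin [9] and Vishik [23]. These constructions give no upper bound for $u(E(t))$, for the following reasons:

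(1.2) (i) To bound $u(E(t))$ by counting coefficients, one needs a bound for $u_r(E)$ that is linear in $r$. Leep's general estimate $u_r(E)\le \frac12 r(r+1)u(E)$ [15] is quadratic.

(ii) Control of the finite extensions of $E$ does not give the expected bound. Colliot-Thélène and Madore [4] found a field $E$ of cohomological dimension $1$ with $u_2(E)\ge5$. By the Amer–Brumer theorem $u(E(t))\ge 5$, although $u(R)\le 2$ for all finite extensions $R/E$.

To our knowledge, it has remained open whether a finitely generated transcendental extension of a field can have a finite $u$-invariant that is not a power of $2$. Our first result supplies the missing tool.

**Theorem 1.1.** *Let $d\ge 3$, and let $q_1,\dots,q_r$ be quadratic forms in $n>(2d+2)r$ variables over a field $F$. Then their common zero locus in $\mathbb P^{n-1}_F$ contains a $d$-admissible closed $F$-subvariety.*

No assumption is made on the forms, so their zero locus may be reducible, nonreduced or of excess dimension. The case $r=1$ follows from Merkurjev's index reduction theorem [19]. The bound on $n$ is optimal for every $r$ (Remark 4.3). Our second result answers the question above.

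**Theorem 1.2.** *Let $E_0$ be a field and $N\ge 8$ an even integer. Then there is a regular extension $E/E_0$ with the following properties:*

(i) *If $F/E$ is finitely generated of transcendence degree $b\ge 0$, then $u(F)=2^bN$. More generally, $u_r(F)=2^bNr$ for every $r\ge1$.*

(ii) *Every finite extension $R$ of $E$ has cohomological $2$-dimension $2$, and the largest index of a central simple $R$-algebra of exponent $2$ is $2^{N/2-1}$.*

(iii) *Each central simple $E_0$-algebra of index not divisible by $2^{N/2}$ keeps its index over $E$.*

The values $N=2,4$ in (i) are realized by $\mathbb C(x)$ and $\mathbb C(x,y)$. Consequently:

(1.3) Every positive multiple of $4$, with the possible exception of $12$, equals $u(E(t))$ for some field $E$.

The plan of the construction is taken from Chipchakov's paper [3]. There, conditions on all finite extensions of a field are imposed at once, by a tower of function fields of transfers of varieties whose effect on Brauer groups is known. Towers of this kind go back to Merkurjev [18; 19]. We apply the plan to transcendental extensions as well. The transfer of a quadric from a finite extension of $E$ is described by a system of quadratic equations over $E$, and so are the points of bounded degree on a quadric over $E(t)$. The latter systems do not define homogeneous varieties, so the index reduction formulae of [20] do not apply to them. Theorem 1.1 takes the place of these formulae.

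Two further ideas are borrowed. Simplifying a system of quadratic forms by weights on the variables and the equations is familiar from the $p$-adic theory (see [8]); we do this by means of Kempf's theorem [11]. Lemma 3.3 is a standard exponential sum estimate in the spirit of Birch [2].

The paper is organized as follows. Section 2 collects known facts. In Section 3 we reduce Theorem 1.1 to semistable systems and bound the singular loci of their subsystems. Section 4 turns these bounds into divisibility properties of Hilbert series and proves Theorem 1.1. Theorem 1.2 is proved in Section 5. Section 6 gives two applications and lists what remains open.

## 2. Preliminaries on systems of quadratic forms, transfers and Schur indices

The first lemma is the classical argument of Lang, Nagata and Greenberg.

**Lemma 2.1.** *Suppose that $u_r(F)\le Mr$ for all $r$. Then, for all $r$:*

(i) *$u_r(R)\le Mr$ for each finite extension $R/F$;*

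(ii) *$u_r(F(t))\le 2Mr$ and $u_r(F((t)))\le 2Mr$.*

*Proof.* After a choice of basis of $R/F$, a system of $r$ forms in $n$ variables over $R$ becomes a system of $r[R:F]$ forms in $n[R:F]$ variables over $F$. This gives (i).

Consider $r$ forms in $n>2Mr$ variables over $F[t]$, with coefficients of degree at most $\delta$. Their zeros with coordinates of degree at most $e$ are the zeros of $r(2e+\delta+1)$ quadratic forms over $F$ in $n(e+1)$ variables. For large $e$ we have $n(e+1)>Mr(2e+\delta+1)$, so a nontrivial zero exists.

By truncation, it follows that $r$ forms in $n>2Mr$ variables over $F[[t]]$ have a primitive common zero modulo every power of $t$. Greenberg's theorem [6] then gives a primitive common zero over $F[[t]]$. $\square$

Lower bounds will come from the following facts (see [12, Chs. V, VI and XIII] and [5]).

(2.1) (i) A tensor product of $e$ quaternion algebras is Brauer equivalent to the Clifford algebra of a form of dimension $2e+2$ and trivial signed discriminant, and conversely. Hence, if such a product is a division algebra over $F$, the corresponding form is anisotropic and $u(F)\ge 2e+2$.

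(ii) By Merkurjev's theorem, every Brauer class of exponent $2$ is the class of the Clifford algebra of an even-dimensional form of trivial signed discriminant. Hence $u(F)\le 2e+2$ implies that algebras of exponent $2$ over $F$ have index at most $2^e$.

(iii) If $F$ has a valuation with value group isomorphic to $\mathbb Z^b$ and residue field $R$, then $u(F)\ge 2^bu(R)$.

The *tensor compositum* of a family of regular extensions of $F$ is the fraction field of their tensor product over $F$. It is again regular over $F$. Rational varieties are $d$-admissible, and the definition shows that finite products of $d$-admissible varieties are $d$-admissible. Since the index of an algebra over a directed union of fields is attained over a member of the union, we obtain:

(2.2) Let $F'$ be a tensor compositum of function fields of $d$-admissible $F$-varieties, $R/F$ a finite extension, and $A$ a central simple $R$-algebra with $2^{d+1}\nmid\mathrm{ind}(A)$. Then $R\otimes_FF'$ is a field over which $A$ keeps its index.

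The last fact is needed only for the assertion on cohomological dimension in Theorem 1.2.

**Proposition 2.2.** *Let $R/F$ be a finite extension and $Y$ the projective quadric of a $3$-fold Pfister form over $R$. Then the Weil transfer of $Y$ from $R$ to $F$ is $d$-admissible for every $d$.*

*Proof.* The index reduction formulae of [20] show that no index drops over the function field of a projective homogeneous variety under a simply connected semisimple group whose Tits algebras are all split. The transfer of $Y$ is homogeneous under the transfer of the spin group of the form. The Tits algebras of this group are split, because the Clifford algebra of a $3$-fold Pfister form is split. The same holds after any extension of $F$. $\square$

## 3. Semistable systems and the singular loci of their subsystems

In this section $N\ge8$ is even. A *system* is a linear map $\lambda\mapsto q_\lambda$ from an $r$-dimensional space $W$ to the space of quadratic forms on an $n$-dimensional space $V$. For $r\ge1$, it is called *semistable* if some homogeneous $SL(V)\times SL(W)$-invariant polynomial of positive degree is nonzero on it. This property is not affected by extension of the ground field.

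**Lemma 3.1.** *Let a system over $F$ satisfy $n>Nr$. Then there is an $F$-subspace $V_1\subseteq V$ on which its zero locus is defined by $r_1$ quadratic forms over $F$, where $\dim V_1>Nr_1$, and either $r_1=0$ or these forms constitute a semistable system.*

*Proof.* We use induction on $r$, and may assume that $r\ge1$ and the system is not semistable. Put $\mu=n/r$. Kempf's theorem [11] states that an unstable vector over a perfect field is driven to $0$ by a one-parameter subgroup defined over that field. Thus there are $F$-coordinates $x_1,\dots,x_n$ on $V$, forms $q_1,\dots,q_r$ corresponding to a basis of $W$, and integers $a_i,b_l$ with $\sum a_i=\sum b_l=0$, such that
$$a_i+a_{i'}\ge b_l+1\quad\text{whenever } x_ix_{i'} \text{ occurs in } q_l .$$

For real $\theta$, let $c(\theta)$ be the number of $i$ with $a_i>\theta$, and $w(\theta)$ the number of $l$ with $(b_l+1)/2>\theta$. These $w(\theta)$ forms vanish on the subspace $V_\theta$ defined by the $c(\theta)$ equations $x_i=0$, $a_i>\theta$. For large $T$,
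$$\int_{-T}^{T}\bigl(c(\theta)-\mu w(\theta)\bigr)\,d\theta=\sum_i(a_i+T)-\mu\sum_l\Bigl(\frac{b_l+1}{2}+T\Bigr)=-\frac n2<0 .$$
So $c(\theta)<\mu w(\theta)$ for some $\theta$. Then $w(\theta)\ge1$ and $\dim V_\theta>\mu(r-w(\theta))\ge N(r-w(\theta))$. Apply the inductive hypothesis to the remaining $r-w(\theta)$ forms on $V_\theta$. $\square$

For the rest of the section the ground field is $\mathbb C$.

**Lemma 3.2.** *Consider a semistable system with $n>Nr$. Let $V'\subseteq V$ and $W'\subseteq W$ be subspaces such that all forms from $W'$ vanish on $V'$. Suppose that $V'$ lies in the radical of $q_\lambda$ for some nonzero $\lambda\in W'$. Then*
$$\operatorname{codim}V'>N(\dim W'+1)/2 .$$

*Proof.* Put $c=\operatorname{codim}V'$ and $w=\dim W'$. Choose coordinates so that $V'$ is given by $x_1=\dots=x_c=0$. Choose a basis of $W$ which starts with $\lambda$ and whose first $w$ elements span $W'$, and let $q_1,\dots,q_r$ be the corresponding forms.

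Replace $x_i$ by $\tau x_i$ for $i\le c$, divide $q_1$ by $\tau^2$, and divide $q_2,\dots,q_w$ by $\tau$. The new system depends polynomially on $\tau$. The value of an invariant of degree $m$ is multiplied by $\tau$ to the power $2mc/n-m(w+1)/r$. For an invariant that is nonzero on the system, this exponent must be nonnegative. Hence $c\ge n(w+1)/(2r)>N(w+1)/2$. $\square$

We shall obtain such pairs $V',W'$ from the following observation, valid for any system.

(3.1) Let $Z\subseteq W$ be a smooth locally closed subvariety on which the rank of $q_\lambda$ is constant. Then, for $\lambda\in Z$, the forms from the tangent space $T_\lambda Z$ vanish on the radical of $q_\lambda$.

Indeed, the radicals form a vector bundle over $Z$. A vector $x$ in the radical of $q_\lambda$ therefore extends, along any arc $\lambda(s)$ in $Z$, to a vector $x(s)$ in the radical of $q_{\lambda(s)}$. Differentiating $q_{\lambda(s)}(x(s))=0$ at $s=0$ gives $q_{\lambda'(0)}(x)=0$.

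**Lemma 3.3.** *For an arbitrary system, let $X\subseteq V$ be its zero locus and $W(\rho)$ the set of $\lambda\in W$ with $q_\lambda$ of rank $\rho$. Then*
$$\dim X\le \dim V-\dim W+\max_\rho\bigl(\dim W(\rho)-\rho/2\bigr),$$
*where $\rho$ runs over the ranks that occur, including $0$.*

*Proof.* Spreading out and specializing, we may assume that the system is defined over a finite field of odd characteristic, without changing $\dim X$ or any $\dim W(\rho)$. For a finite extension $\mathbb F_Q$ of this field with a nontrivial additive character $\psi$,
$$|X(\mathbb F_Q)|=Q^{-\dim W}\sum_{\lambda\in W(\mathbb F_Q)}\ \sum_{x\in V(\mathbb F_Q)}\psi(q_\lambda(x)).$$
When $\lambda\in W(\rho)$, the inner Gauss sum has absolute value $Q^{\dim V-\rho/2}$. The number of such $\lambda$ is $O(Q^{\dim W(\rho)})$. By the Lang–Weil estimate [13], $|X(\mathbb F_Q)|\ge\frac12Q^{\dim X}$ for infinitely many $Q$. The inequality follows. $\square$

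**Proposition 3.4.** *Consider a semistable system with $n>Nr$. For $0\le j<r$, let $W_j\subseteq W$ be a general subspace of codimension $j$, and $X_j\subseteq V$ the zero locus of the forms from $W_j$. Then $X_j$ is a complete intersection of dimension $n-r+j$, and its singular locus has codimension at least $N+4j$ in $X_j$.*

*Proof.* Partition $W\setminus\{0\}$ into finitely many smooth irreducible locally closed cones, on each of which the rank is constant. By Bertini's theorem, a general $W_j$ meets them transversally. Denote by $V_\lambda$ the radical of $q_\lambda$. The subset of $X_j$ where the Jacobian matrix of its $r-j$ equations has rank less than $r-j$ is
$$\Sigma=\bigcup_{0\ne\lambda\in W_j}(X_j\cap V_\lambda).$$

Fix one of the cones $Z$ that meets $W_j$. Let $w$ be its dimension and $\rho$ the rank of its forms. Then $Z\cap W_j$ has dimension $w-j\ge1$. Let $\lambda\in Z\cap W_j$. We have $\lambda\in T_\lambda Z$, since $Z$ is a cone. So (3.1) and Lemma 3.2, applied to $V_\lambda$ and $T_\lambda Z$, give

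(3.2) $\quad \rho>N(w+1)/2\ge N(j+2)/2$.

We estimate $\dim(X_j\cap V_\lambda)$ by applying Lemma 3.3 to the restrictions to $V_\lambda$ of the forms from $W_j$. Let $Z'\subseteq W_j$ be an irreducible component of the set where this restriction has rank $\rho'$, and put $w'=\dim Z'$. Take a smooth point $\nu\in Z'$, and let $V'$ be the radical of $q_\nu|_{V_\lambda}$. It has codimension $\rho+\rho'$ in $V$.

By (3.1), the forms from $W'=T_\nu Z'+T_\lambda Z$ vanish on $V'$. We have $T_\nu Z'\subseteq W_j$, while $T_\lambda Z$ maps onto $W/W_j$ by transversality. Hence $\dim W'\ge w'+j$. As $\lambda\in W'$ and $V'\subseteq V_\lambda$, Lemma 3.2 yields $\rho+\rho'>N(w'+j+1)/2$. Since $N\ge4$, it follows that
$$w'-\rho'/2<2\rho/N-j-1 .$$
Lemma 3.3 now shows that
$$\dim(X_j\cap V_\lambda)<(n-r+j)-\rho+2\rho/N-j-1 .$$

The space $V_\lambda$ depends only on the line through $\lambda$. These lines form a family of dimension $w-j-1$, which is less than $2\rho/N-j-2$ by (3.2). Therefore the part of $\Sigma$ contributed by $Z$ has dimension less than
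$$(n-r+j)-\rho(1-4/N)-2j-3 .$$
Using (3.2) once more, we get
$$\rho(1-4/N)+2j+3>\tfrac12(N-4)(j+2)+2j+3=N+Nj/2-1 .$$
As $N$ is even and $N\ge 8$, this proves that
$$\dim\Sigma\le(n-r+j)-(N+Nj/2)\le(n-r+j)-(N+4j).$$

Every component of $X_j$ has dimension at least $n-r+j$, so none lies in $\Sigma$. Outside $\Sigma$, the scheme $X_j$ is smooth of dimension $n-r+j$. The proposition is proved. $\square$

## 4. Hilbert series of graded modules and the proof of Theorem 1.1

For a finitely generated graded module $M$, put $H_M(z)=\sum_i(\dim M_i)z^i$. We set $y=1-z$.

**Lemma 4.1.** *Let $B$ be the graded coordinate ring of a cone $X\subseteq\mathbb C^n$ which is a complete intersection of quadrics. Suppose that the singular locus of $X$ contains the origin and has codimension at least $2c$ in $X$, where $c\ge1$. Then, for every finitely generated graded $B$-module $M$, the quotient $H_M/H_B$ is a power series in $y$ whose coefficients at $y^0,\dots,y^{c-1}$ are integers.*

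*Proof.* Choose $e=\dim X-2c$ general linear forms. They are a regular sequence in $B$. By Bertini's theorem, they cut out the cone over a smooth projective complete intersection $Y\subset\mathbb P$ of dimension $2c-1$, where $\mathbb P$ is a linear subspace of $\mathbb P^{n-1}$.

Replace $B$ by its quotient by these forms, and $M$ by the alternating sum of its Koszul homology modules with respect to them. Both Hilbert series are multiplied by $y^e$. So we may assume that $Y=\operatorname{Proj}B$ and that $M$ is a virtual module. Let $\xi\in K_0(Y)$ be its class.

By the Lefschetz theorem [14, Sect. 3.1], $\pi_i(\mathbb P,Y)=0$ for $i\le 2c-1$. Hence a linear embedding $\mathbb P^{c-1}\to\mathbb P$ is homotopic to a continuous map $g\colon\mathbb P^{c-1}\to Y$. This map induces isomorphisms on cohomology in degrees at most $2c-2$.

The topological $K$-group of $\mathbb P^{c-1}$ is generated as a ring by $1-[\mathcal O(-1)]$. So there is a polynomial $f\in\mathbb Z[y]$ for which the class
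$$\xi'=\xi-f(1-[\mathcal O_Y(-1)])$$
satisfies $g^*\xi'=0$. The Chern character of $\xi'$ thus vanishes in degrees at most $2c-2$. By the Riemann–Roch theorem, the polynomial $k\mapsto\chi(Y,\xi'(k))$ has degree at most $c-1$.

In other words, $H_M-f(y)H_B$ has a pole of order at most $c$ at $z=1$. The pole of $H_B$ has order $2c$. Hence $H_M/H_B\equiv f(y)\pmod{y^c}$. $\square$

From now on $d\ge3$ and $N=2d+2$. Let $B$ be the coordinate ring of the zero locus in $V$ of a semistable system over $\mathbb C$ with $n>Nr$. By Proposition 3.4 with $j=0$, it is a complete intersection that is regular in codimension one. So it is normal and, being graded with $B_0=\mathbb C$, it is a domain.

**Proposition 4.2.** *Let $M$ be a finitely generated graded $B$-module, concentrated in nonnegative degrees. Suppose that every $\dim M_i$ is divisible by an integer $m$ with $2^{d+1}\nmid m$. Then the rank of $M$ over $B$ is divisible by $m$.*

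*Proof.* Put $G=H_M/H_B$. This function is regular at $z=1$, and $G(1)$ is the rank of $M$. We have $H_B=(1-z^2)^r/(1-z)^n$, and $(1-z)^nH_M$ is a polynomial with coefficients in $m\mathbb Z$. Hence $(1+z)^rG\in m\mathbb Z[z]$. Dividing by powers of $1+z$, we can write

(4.1) $\quad G=G_0+\sum_{i=1}^r c_i(1+z)^{-i}$, with $G_0\in m\mathbb Z[z]$ and $c_i\in m\mathbb Z$.

We claim that $2^{d+i}$ divides $c_i$ for every $i$. Fix $j$ with $0\le j<r$. Arguing by descending induction, assume the claim for $i\ge j+2$.

Regard $M$ as a module over the coordinate ring $B^{(j)}$ of the cone $X_j$ of Proposition 3.4. The singular locus of $X_j$ has codimension at least $N+4j=2(d+1+2j)$, and
$$H_M/H_{B^{(j)}}=(1-z^2)^jG=y^j(1+z)^jG .$$
By Lemma 4.1 with $c=d+1+2j$, the coefficient of $y^{d+j}$ in $(1+z)^jG$ is an integer.

Since $1+z=2-y$, formula (4.1) shows that this coefficient is congruent modulo $\mathbb Z$ to
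$$\sum_{l=1}^{r-j}\binom{d+j+l-1}{l-1}\frac{c_{j+l}}{2^{d+j+l}} .$$
The terms with $l\ge2$ are integers by the inductive hypothesis. Hence $c_{j+1}/2^{d+j+1}$ is an integer, which proves the claim.

Each $c_i/2^i$ is thus divisible by $2^d$ and by the odd part of $m$, and therefore by $m$. It follows that $G(1)=G_0(1)+\sum_ic_i/2^i$ is divisible by $m$. $\square$

*Proof of Theorem 1.1.* Apply Lemma 3.1. If $r_1=0$, the zero locus contains the projective space $\mathbb P(V_1)$, which is $d$-admissible. So we may assume that the given system is semistable, and we show that its zero locus $X\subset\mathbb P^{n-1}_F$ is $d$-admissible.

The system is defined over a finitely generated field, which embeds in $\mathbb C$. By the remark preceding Proposition 4.2, $X$ is geometrically integral.

Let $L/F$ be a field extension and $D$ a central division $L$-algebra of degree $m$, where $2^{d+1}\nmid m$. Let $m'$ be the index of $D\otimes_LL(X)$; it divides $m$. Denote by $B_L$ the homogeneous coordinate ring of $X_L$.

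A minimal right ideal $I$ of $D\otimes_LL(X)$ has dimension $mm'$ over $L(X)$. The field $L(X)$ consists of the fractions of degree zero in the fraction field $\Phi$ of $B_L$. Hence
$$J=(I\otimes_{L(X)}\Phi)\cap(D\otimes_LB_L)$$
is a graded right ideal of $D\otimes_LB_L$, and it is a finitely generated $B_L$-module of rank $mm'$. Each component $J_i$ is a vector space over $D$, so $m^2$ divides $\dim_LJ_i$.

Over an algebraic closure $\overline L$, the algebra $D$ becomes a matrix algebra of degree $m$. Therefore $J\otimes_L\overline L$ is a direct sum of $m$ copies of a graded module $M$. This module has rank $m'$, and all its components have dimensions divisible by $m$.

The system and $M$ are defined over a finitely generated subfield of $\overline L$. Embedding this subfield in $\mathbb C$, we deduce from Proposition 4.2 that $m$ divides $m'$. Thus $m'=m$, and Theorem 1.1 is proved. $\square$

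**Remark 4.3.** Suppose that $D$ is a division algebra over $F$ which is a tensor product of $d$ quaternion algebras. Let $\varphi$ be a form of dimension $2d+2$ associated with it as in (2.1) (i). Consider $r$ copies of $\varphi$ in disjoint sets of variables, so that $n=(2d+2)r$. If they have a common nontrivial zero over an extension of $F$, then $\varphi$ is isotropic there, and $D$ ceases to be a division algebra. So the inequality in Theorem 1.1 cannot be weakened.

## 5. Proof of Theorem 1.2

Put $d=N/2-1$. We obtain $E$ as the union of a tower $E_0\subset E_1\subset E_2\subset\cdots$. Given $E_k$, let $E_k'=E_k(x_1,\dots,x_{2d})$ be a rational function field in new variables. Consider the following varieties over $E_k'$:

(5.1) (i) For each system of $r$ quadratic forms in more than $Nr$ variables over $E_k'$, a $d$-admissible subvariety of its zero locus, chosen by Theorem 1.1.

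(ii) For each finite extension $R'$ of $E_k'$ in a fixed algebraic closure, and each $3$-fold Pfister form over $R'$, the Weil transfer to $E_k'$ of its quadric.

By Proposition 2.2, all these varieties are $d$-admissible. Let $E_{k+1}$ be the tensor compositum of their function fields over $E_k'$, and put $E=\bigcup_kE_k$. The field $E$ is regular over every $E_k$ and $E_k'$. Repeated application of (2.2) gives:

(5.2) Let $R'$ be a finite extension of some $E_k'$, and $A$ a central simple $R'$-algebra with $2^{d+1}\nmid\mathrm{ind}(A)$. Then $A$ keeps its index over $R'\otimes_{E_k'}E$.

As indices do not change from $E_0$ to $E_0'$, this proves Theorem 1.2 (iii).

Every system over $E$ is defined over some $E_k$. So (5.1) (i) shows that $u_r(E)\le Nr$ for all $r$. A finitely generated extension $F/E$ of transcendence degree $b$ is finite over a rational function field $E(t_1,\dots,t_b)$. Hence, by Lemma 2.1,

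(5.3) $\quad u_r(F)\le2^bNr$ for all $r\ge1$.

Let now $R$ be a finite extension of $E$. For large $k$, we have $R=R_k\otimes_{E_k}E$ with $R_k/E_k$ finite. The algebra
$$D=(x_1,x_2)\otimes(x_3,x_4)\otimes\dots\otimes(x_{2d-1},x_{2d})$$
is a division algebra of degree $2^d$ over $R_k\otimes_{E_k}E_k'=R_k(x_1,\dots,x_{2d})$. By (5.2), it remains a division algebra over $R$. It follows from (2.1) (i) and (5.3) that $u(R)=N$. By (2.1) (ii), the largest index of an algebra of exponent $2$ over $R$ is $2^d$.

For $F$ as above, extend to $F$ the valuation of $E(t_1,\dots,t_b)$ defined by the embedding in $E((t_1))\cdots((t_b))$. The value group of the extension is isomorphic to $\mathbb Z^b$, and its residue field is a finite extension of $E$. So (2.1) (iii) gives $u(F)\ge2^bN$, whence $u_r(F)\ge2^bNr$. Together with (5.3), this proves Theorem 1.2 (i).

Finally, a $3$-fold Pfister form over $R$ is defined over $R_k\otimes_{E_k}E_k'$ for some large $k$. The transfer of its quadric has a point over $E_{k+1}$, by (5.1) (ii), so the form is isotropic over $R$. By the theorem of Merkurjev–Suslin and Rost, $H^3(R,\mathbb Z/2)$ is generated by symbols, and therefore vanishes. This holds for all finite extensions of $E$, so each of them has cohomological $2$-dimension at most $2$. The algebra $D$ shows that equality holds. Theorem 1.2 is proved. $\square$

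## 6. Applications to complete fields and to indices of algebras

Harbater, Hartmann and Krashen [7] define the *strong $u$-invariant* of a field $K$. It is the least $s$ such that $u(R)\le s$ for finite extensions $R/K$ and $u(F)\le2s$ for function fields $F/K$ in one variable. By Theorem 1.2 and the examples preceding (1.3), it takes every positive even value except possibly $6$. The fields of Theorem 1.2 also give new values over complete base fields.

**Corollary 6.1.** *Let $E$ and $N$ be as in Theorem 1.2, and put $K=E((\pi_1))\cdots((\pi_m))$. Then $u(F)=2^{m+b}N$ for every finitely generated extension $F/K$ of transcendence degree $b$.*

*Proof.* The upper bound follows from Lemma 2.1. The field $F$ has a valuation with value group isomorphic to $\mathbb Z^{m+b}$ and residue field finite over $E$. So the lower bound follows from (2.1) (iii). $\square$

Over a $C_i$-field, $r$ quadratic forms in more than $2^ir$ variables have a common nontrivial zero. By (2.1) (ii), algebras of exponent $2$ then have index at most $2^{2^{i-1}-1}$ (see [17] for other exponents). Theorem 1.2 with $N=2^i$ shows that this estimate cannot be improved by using quadratic equations alone.

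**Corollary 6.2.** *For each $i\ge3$, there is a field $E$ with $u_r(E)=2^ir$ for all $r$, over which some division algebra of exponent $2$ has degree $2^{2^{i-1}-1}$.* $\square$

**Remark 6.3.** The assumption $N\ge8$ enters through the inequality $Nj/2\ge4j$ in Proposition 3.4, and we do not know whether Theorem 1.2 holds for $N=6$. Odd values of $N$ and fields of positive characteristic are not treated here. Our results also leave open whether $u(K(t))$ is finite for every field $K$ with $u(K)<\infty$.

## References

[1] K.J. Becher, N. Daans, V. Mehmeti, The $u$-invariant of function fields in one variable. Preprint, arXiv:2502.13086.

[2] B.J. Birch, Forms in many variables. Proc. Roy. Soc. Ser. A 265 (1962), 245–263.

[3] I.D. Chipchakov, On the Brauer groups of quasilocal fields and the norm groups of their finite Galois extensions. Preprint, arXiv, July 2007.

[4] J.-L. Colliot-Thélène, D.A. Madore, Surfaces de Del Pezzo sans point rationnel sur un corps de dimension cohomologique un. J. Inst. Math. Jussieu 3 (2004), 1–16.

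[5] R. Elman, N. Karpenko, A. Merkurjev, The Algebraic and Geometric Theory of Quadratic Forms. Amer. Math. Soc. Colloq. Publ. 56, Providence, RI, 2008.

[6] M.J. Greenberg, Rational points in Henselian discrete valuation rings. Publ. Math. IHÉS 31 (1966), 59–64.

[7] D. Harbater, J. Hartmann, D. Krashen, Applications of patching to quadratic forms and central simple algebras. Invent. Math. 178 (2009), 231–263.

[8] D.R. Heath-Brown, Zeros of systems of $p$-adic quadratic forms. Compos. Math. 146 (2010), 271–287.

[9] O.T. Izhboldin, Fields of $u$-invariant 9. Ann. of Math. 154 (2001), 529–587.

[10] I. Kaplansky, Quadratic forms. J. Math. Soc. Japan 5 (1953), 200–207.

[11] G.R. Kempf, Instability in invariant theory. Ann. of Math. 108 (1978), 299–316.

[12] T.Y. Lam, Introduction to Quadratic Forms over Fields. Graduate Studies in Math. 67, Amer. Math. Soc., Providence, RI, 2005.

[13] S. Lang, A. Weil, Number of points of varieties in finite fields. Amer. J. Math. 76 (1954), 819–827.

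[14] R. Lazarsfeld, Positivity in Algebraic Geometry, I. Springer-Verlag, Berlin, 2004.

[15] D.B. Leep, Systems of quadratic forms. J. Reine Angew. Math. 350 (1984), 109–116.

[16] D.B. Leep, The $u$-invariant of $p$-adic function fields. J. Reine Angew. Math. 679 (2013), 65–73.

[17] E. Matzri, Symbol length in the Brauer group of a field. Trans. Amer. Math. Soc. 368 (2016), 413–427.

[18] A.S. Merkurjev, Divisible abelian groups are Brauer groups. Uspekhi Mat. Nauk 40 (1985), No 2, 213–214 (Russian; Engl. transl. in Documenta Math., 2015, 461–462).

[19] A.S. Merkurjev, Simple algebras and quadratic forms. Izv. Akad. Nauk SSSR Ser. Mat. 55 (1991), 218–224 (Russian).

[20] A.S. Merkurjev, I.A. Panin, A.R. Wadsworth, Index reduction formulas for twisted flag varieties. I, K-Theory 10 (1996), 517–596; II, K-Theory 14 (1998), 101–196.

[21] R. Parimala, V. Suresh, The $u$-invariant of the function fields of $p$-adic curves. Ann. of Math. 172 (2010), 1391–1405.

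[22] A. Pfister, Quadratic Forms with Applications to Algebraic Geometry and Topology. London Math. Soc. Lecture Note Ser. 217, Cambridge Univ. Press, 1995.

[23] A. Vishik, Fields of $u$-invariant $2^r+1$. In: Algebra, Arithmetic, and Geometry, II, Progr. Math. 270, Birkhäuser, Boston, 2009, 661–685.
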